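\documentclass{amsart}
\usepackage{amssymb,enumerate,tikz}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Nesetril}{Ne\v{s}et\v{r}il}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Col}{\textsc{-Col}}
\newcommand{\Deg}{\mathcal{D}}
\newcommand{\Pla}{\mathcal{P}}
\newcommand{\lft}{\mathrm{left}}
\newcommand{\dwn}{\mathrm{down}}

\begin{document}
\title[Universal structures and the failure of dichotomy]{Universal Structures and the Failure of Dichotomy for Planar and Bounded-Degree Colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $H$-colouring has no complexity dichotomy when the input is required to be \emph{planar}, or to have \emph{degree at most $\Delta$} for a fixed $\Delta\geq 3$. For each of these restrictions and for \emph{every} language $L$ in NP, there is a finite graph $H$ whose restricted colouring problem is polynomial-time equivalent to $L$. Hence, unless $\mathrm{P}=\mathrm{NP}$, some of these problems are neither in P nor NP-complete, which cannot happen for unrestricted inputs. The same holds for finite-domain constraint satisfaction problems in which each variable occurs at most twice. The graph $H$ is one of the universal structures with which Madelaine turned forbidden patterns problems into constraint satisfaction problems on sparse classes. We combine them with the observation that planarity, or a degree bound, can play the part of the inequality symbol in Feder and Vardi's simulation of NP.
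\end{abstract}
\maketitle

\section*{Introduction}

The \emph{$H$-colouring problem} asks whether an input graph has a homomorphism to a fixed finite graph $H$. It generalises ordinary graph colouring and is the standard example of a constraint satisfaction problem. Hell and \Nesetril{}~\cite{HN90} proved that it is always either in P or NP-complete. Feder and Vardi~\cite{FV} conjectured the same \emph{dichotomy} for all finite templates, and Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk} proved their conjecture. In NP at large there is no such dichotomy unless $\mathrm{P}=\mathrm{NP}$, by Ladner's theorem~\cite{Lad}.

Much less is known under the two classical restrictions on the input, bounded degree and planarity. Both create new tractable cases. Brooks' theorem decides $3$-colourability of graphs of degree at most three, and a planar graph is homomorphic to the Clebsch graph exactly when it has no triangle~\cite{Nas}. The classification for bounded degree was taken up by H\"aggkvist and Hell~\cite{HH} and by Galluccio, Hell and \Nesetril{}~\cite{GHN}. Siggers~\cite{Sig} showed that every NP-complete case remains so under some degree bound, but this bound depends on $H$. For planar inputs, MacGillivray and Siggers~\cite{MS} proved NP-completeness for certain families of templates. Full dichotomies are known for related problems: list colouring under a degree bound of at least three~\cite{FHH}, and planar constraint satisfaction over a two-element domain~\cite{DK,KKR}. As far as we know, the basic question has remained open for both restrictions. \emph{Is every $H$-colouring problem either in P or NP-complete on planar graphs, or on graphs of degree at most a fixed $\Delta\geq3$?}

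We show that the answer is negative in both cases, unless $\mathrm{P}=\mathrm{NP}$. In fact, these problems realise the complexity of every language in NP.

Our tool comes from the study of \emph{forbidden patterns problems}. Such a problem asks for a vertex colouring of the input that avoids homomorphic images of finitely many connected coloured graphs. These problems correspond to Feder and Vardi's logic MMSNP, and in general they are not $H$-colouring problems. Building on the restricted dualities of H\"aggkvist and Hell~\cite{HH} and of \Nesetril{} and Ossona de Mendez~\cite{NOdM}, Madelaine~\cite{Mad} proved that on planar graphs and on graphs of bounded degree they all are: the template is a finite \emph{universal structure}. This was presented as a collapse of the logic. We use it in the other direction, as a way of specifying a template $H$ by local rules.

Local rules alone do not suffice, because MMSNP has a dichotomy. Feder and Vardi showed that it reaches every complexity in NP once inequalities are allowed~\cite{FV}. Inequalities serve there to say that a square of a computation table has \emph{at most one} neighbour in each direction, which no homomorphic obstruction can express. Our contribution is to make the class of inputs say it instead. Under a degree bound, a pattern can use up all the edges at a vertex. In a planar graph, a second copy of a large enough pattern cannot branch away from the first without creating a $K_{3,3}$ minor. The overall plan of the simulation (an oblivious machine, and a mark that spreads over a grid from one corner) is Feder and Vardi's. Labelling vertices by pairwise incomparable graphs is also a standard device~\cite{HN04}.

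Section~\ref{sec:prelim} recalls the universal structures, states our two main theorems and prepares a tiling problem. Section~\ref{sec:degree} treats bounded degree, which is the simpler case and introduces the whole construction. Section~\ref{sec:planar} treats planar graphs. In Section~\ref{sec:complexity}, we derive intermediate problems, the result on two occurrences per variable, and an undecidability result. We close with open questions and related work.

\section{Preliminaries}\label{sec:prelim}

\subsection{Colouring problems and forbidden patterns problems}
Graphs are finite, undirected and simple, unless we say otherwise. A \emph{homomorphism} $G\to H$ is a map on vertices that sends edges to edges. For a class $\mathcal{C}$ of graphs, $H\Col(\mathcal{C})$ is the set of graphs in $\mathcal{C}$ that have a homomorphism to $H$. We write $\Deg_\Delta$ for the class of graphs of maximum degree at most $\Delta$, and $\Pla$ for the class of planar graphs. Two problems are \emph{equivalent} if each has a polynomial-time Turing reduction to the other.

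Let $\mathcal{V}$ be a finite set of colours. A \emph{colouring} of a graph is any map from its vertices to $\mathcal{V}$, and a \emph{pattern} is a connected graph together with a colouring. Given a finite set $\mathfrak{F}$ of patterns, a colouring of $G$ is \emph{valid} if no member of $\mathfrak{F}$ has a colour-preserving homomorphism to the coloured graph $G$.

\subsection{Universal structures}
We need the following case of the main theorem of~\cite{Mad}, which holds for every class with low tree-depth decomposition and also allows edge colours. The version with vertex colours was found independently by Kun and \Nesetril{}; see~\cite{KN} and the discussion in~\cite{Mad}.

\begin{thm}[\cite{Mad}]\label{thm:universal}
Let $\mathcal{C}$ be $\Deg_\Delta$ or $\Pla$, and let $\mathfrak{F}$ be a finite set of patterns. There is a finite graph $H$, possibly with loops, such that a graph $G\in\mathcal{C}$ has a valid colouring if, and only if, $G\to H$.
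\end{thm}

The original statement is about relational structures. To obtain the form above, view graphs and patterns as symmetric relations, and keep only those arcs of the universal structure whose reverse is also present.

\subsection{Restricted colouring problems}
Say that a problem $A$ \emph{reduces conjunctively} to $L$ if a polynomial-time algorithm, on each input, either correctly rejects it or produces a list of words which all belong to $L$ exactly when the input is in $A$. Our main results are the following.

\begin{thm}\label{thm:degree}
Let $\Delta\geq3$ and $L\in\mathrm{NP}$. There is a graph $H$ such that $L$ has a polynomial-time many-one reduction to $H\Col(\Deg_\Delta\cap\Pla)$, and $H\Col(\Deg_\Delta)$ reduces conjunctively to $L$.
\end{thm}

\begin{thm}\label{thm:planar}
Let $L\in\mathrm{NP}$. There is a graph $H$ such that $L$ has a polynomial-time many-one reduction to $H\Col(\Deg_9\cap\Pla)$, and $H\Col(\Pla)$ reduces conjunctively to $L$.
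\end{thm}

\subsection{Pictures and tilings}
A \emph{picture} $\pi$ is a rectangle $\{1,\dots,w\}\times\{1,\dots,h\}$ of \emph{positions}, with $w,h\geq2$, together with a word $u\in\{0,1,\square\}^w$. The \emph{label} $\lambda(i,j)$ of a position records $i\bmod4$, $j\bmod 4$, the letter $u_i$, and four \emph{flags} called left, right, bottom and top. These flags are present when $i=1$, $i=w$, $j=1$ and $j=h$, respectively. Let $\Lambda$ be the finite set of all labels.

A \emph{tiling system} consists of a finite set $T$ of tiles, a list $T_\lambda\subseteq T$ for each label $\lambda$, and two binary relations on $T$, horizontal and vertical. A \emph{tiling} of a picture gives each position a tile from the list of its label, so that horizontally and vertically consecutive tiles are in the corresponding relation. The next lemma is the usual encoding of computations. We use an oblivious machine so that pictures which are too small cause no difficulty.

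\begin{lem}\label{lem:tiles}
For every $L\in\mathrm{NP}$ there is a tiling system with the following properties.
\begin{enumerate}[(a)]
\item From a word $x$ we can compute in polynomial time a picture that has a tiling if, and only if, $x\in L$.
\item Given a picture, in time polynomial in $wh$ we can either decide whether it has a tiling, or compute a word $x$ such that it has a tiling if, and only if, $x\in L$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $L\subseteq\{0,1\}^*$. Take a nondeterministic machine for $L$, with one tape infinite to the right, that is \emph{oblivious}: all computations on inputs of length $n$ make the same head movements, and halt after the same polynomially bounded number $t(n)$ of steps. (The machine marks off polynomially many squares and then simulates one step per sweep, for a fixed polynomial number of sweeps.) Let $s(n)$ be the rightmost square it visits. Both $t(n)$ and $s(n)$ are found by running one computation.

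A tile describes one square during one step. It records a letter, and the content of the square before and after the step, where a content is a tape symbol together with a state if the head is present. For each side of the square, it also records the state and direction of the head if the head crosses that side. We admit the tiles that follow a transition, those in which the head arrives from one side, and those in which nothing happens because the head is absent or has accepted. No tile has a rejecting state in its earlier content.

Horizontal neighbours must agree on their common side, and the letter $\square$ may only be followed by $\square$. Vertical neighbours must agree on their common content. The lists force the letter of a tile to be that of its label, and the bottom row to start from the tape $u$ with the head on the first square in the initial state. They forbid any crossing of the left border, and they let the head leave, but not enter, through the right border.

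If $u$ is not of the form $x\square\cdots\square$ with $x\in\{0,1\}^*$, there is no tiling. Otherwise, row $j$ starts from a configuration reached on $x$ after $j-1$ steps, and nothing changes once the head has left the picture or accepted. If $h\leq t(|x|)$ or $w<s(|x|)$, then no rejecting state is ever displayed, so every computation gives a tiling. In the remaining case the tilings are given by the accepting computations on $x$. Both claims follow.
\end{proof}

For the rest of the paper we fix $L$ and such a tiling system.

\section{Bounded Degree}\label{sec:degree}

This section proves Theorem~\ref{thm:degree}. We first describe the argument informally. A picture is encoded by a planar graph that has one small \emph{cell} for each position. Pendant \emph{markers} record the labels, and also raise the degrees to $\Delta$. The real task is to control the inputs that do not encode a picture. Uncoloured patterns reject every input that does not locally map to a genuine encoding. In the other inputs, two copies of a small piece of an encoding can overlap only in matching vertices, so the degree bound leaves each cell at most one neighbour in each direction. Coloured patterns then spread a mark upwards and to the right from every bottom-left cell. The mark can reach a top-right cell only by filling a complete rectangle, and only then do the patterns demand a tiling. These rectangles are disjoint, so an arbitrary input amounts to a list of pictures. Finally, Theorem~\ref{thm:universal} replaces the patterns by a single graph $H$.

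\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=2.6,v/.style={circle,fill,inner sep=1.3pt}]
\draw[dotted] (-.5,-.5) rectangle (.5,.5);
\draw (-.5,0)--(-.25,-.25)--(0,-.5) (-.25,-.25)--(.25,.25) (.5,0)--(.25,.25)--(0,.5);
\foreach \x/\y in {0/0,-.25/-.25,.25/.25,-.5/0,.5/0,0/-.5,0/.5} \node[v] at (\x,\y){};
\node at (-.07,.07){$o$};\node at (-.33,-.33){$p$};\node at (.33,.33){$q$};
\begin{scope}[shift={(1.8,0)}]
\draw (-.5,-.5) rectangle (.5,.5);\draw (-.25,-.25) rectangle (.25,.25);
\foreach \x in {-1,1} \foreach \y in {-1,1} {
 \draw (.5*\x,.5*\y)--(.25*\x,.25*\y);
 \node[v] at (.5*\x,.5*\y){};\node[v] at (.25*\x,.25*\y){};}
\node at (.16,.16){$o$};
\end{scope}
\end{tikzpicture}
\caption{The graph $K$ in Section~\ref{sec:degree} (left) and in Section~\ref{sec:planar} (right).}
\label{fig:cells}
\end{figure}

\subsection{Encoding pictures}
Let $K$ be the plane tree on the left of Figure~\ref{fig:cells}. Its vertices are $o=(0,0)$, $p=(-\frac14,-\frac14)$, $q=(\frac14,\frac14)$ and the four \emph{midpoints} $(\pm\frac12,0)$, $(0,\pm\frac12)$. The vertex $p$ is adjacent to $o$, $(-\frac12,0)$ and $(0,-\frac12)$. The vertex $q$ is adjacent to $o$, $(\frac12,0)$ and $(0,\frac12)$.

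A \emph{block} is a labelled rectangle of positions, with both sides at most $3$, cut out of some picture. We identify blocks that differ by a label-preserving translation. Such a translation lies in $4\Z^2$, and there are finitely many blocks. If $Q$ is a block or a picture, its \emph{skeleton} $S(Q)$ is the union of the translates $K+c$ for $c\in Q$. It is a connected bipartite plane graph.

Each translate of $p$ or $q$ will carry $\Delta-3$ markers, and every other vertex of the skeleton will carry $\Delta-2$. The \emph{name} of the $i$th marker at $v$ consists of $i$ and the class of $v$ modulo $4\Z^2$, together with the label $\lambda(c)$ if $v=o+c$. Number the possible names $1,\dots,k$ and fix an odd integer $\ell>3k$. Let $M_r$ be the subdivision of $K_4$ in which the three pairs of opposite edges become paths, called \emph{threads}, of lengths $\ell-r$, $\ell$ and $\ell+r$. Fix a vertex of degree two in $M_r$ as its \emph{root}. A marker with name $r$ at $v$ is a new copy of $M_r$ whose root is joined to $v$ by an edge.

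We write $\Gamma(Q)$ for the skeleton $S(Q)$ with all its markers. It belongs to $\Deg_\Delta\cap\Pla$. The vertices of the skeleton and the roots are called \emph{principal}.

\begin{lem}\label{lem:marker}
Every homomorphism from $M_r$ to a graph $\Gamma(\pi)$ maps $M_r$ into a marker with name $r$.
\end{lem}
\begin{proof}
The four triangles of $K_4$ give cycles of length $3\ell$ in $M_r$, and the other cycles of $M_r$ are even. The skeleton is bipartite and markers are attached by bridges. So every odd cycle of $\Gamma(\pi)$ lies in a marker and has length $3\ell$. Consequently each of the four odd cycles of $M_r$ is mapped bijectively onto a cycle in a marker. Any two of them share an edge, so all of $M_r$ is mapped into one marker, with name $r'$ say.

Any two edges of $M_r$ with a common end lie on a common odd cycle, so they have distinct images. Thus vertices of degree three go to vertices of degree three of that marker, and each thread goes to a concatenation of threads. As $2(\ell-k)>\ell+k$, it goes to a single thread. Hence $\ell+r\in\{\ell-r',\ell,\ell+r'\}$, and $r=r'$.
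\end{proof}

\begin{lem}\label{lem:rigid}
Let $Q$ be a block, $\pi$ a picture and $\theta:\Gamma(Q)\to\Gamma(\pi)$ a homomorphism. There is $z\in4\Z^2$ such that $Q+z$ lies in $\pi$ with the same labels, $\theta(v)=v+z$ for every vertex $v$ of $S(Q)$, and $\theta$ sends the root of the $i$th marker at $v$ to the root of the $i$th marker at $v+z$.
\end{lem}
\begin{proof}
Call the translates of $o$ and of the midpoints \emph{main} vertices. Each carries a marker, and no two are adjacent. Call two main vertices \emph{close} if they have a common neighbour. The main vertices of $S(Q)$ are connected under closeness.

Let $v$ and $v'$ be close. By Lemma~\ref{lem:marker}, their first markers are mapped into markers at vertices $v_*$ and $v'_*$ that are congruent to $v$ and $v'$ modulo $4\Z^2$. These are distinct main vertices, so their distance in $\Gamma(\pi)$ is at least $2$. A walk between the two image markers must use both bridges, so it has length at least $4$. The path between the two roots through $v$ and $v'$ has length exactly $4$. It follows that $\theta(v)=v_*$ and $\theta(v')=v'_*$.

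So $\theta(v)=v+z_v$ with $z_v\in4\Z^2$, for each main vertex $v$. Close vertices are at distance at most $1$ in the maximum norm, and so are their images. Hence $z_v=z_{v'}$ for close vertices, and $z_v$ is a constant $z$. Each translate of $p$ or $q$ is the only common neighbour of two main vertices, so it too is translated by $z$.

The root of a marker at $v$ is sent to a neighbour of $v+z$ that lies in a marker of the same name, and the corresponding root is the only such vertex. Finally, the names of the markers at $o+c$ and $o+c+z$ show that $c+z$ is a position of $\pi$ with label $\lambda(c)$.
\end{proof}

\subsection{Clean graphs}
Let $b$ be twice the largest order of $\Gamma(Q)$ over all blocks $Q$. A graph $G$ is \emph{clean} if each of its connected subgraphs with at most $b$ vertices has a homomorphism to $\Gamma(\pi)$ for some picture $\pi$. In a clean graph, any two overlapping images of blocks can be carried together into a genuine encoding, where Lemma~\ref{lem:rigid} applies.

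\begin{lem}\label{lem:align}
Let $G$ be clean, let $Q$ be a block, and let $\varphi,\psi:\Gamma(Q)\to G$ be homomorphisms. If $x$ and $y$ are principal and $\varphi(x)=\psi(y)$, then $x=y$. In particular, $\varphi$ is injective on principal vertices.
\end{lem}
\begin{proof}
The union of the two images is connected and has at most $b$ vertices, so it has a homomorphism $\eta$ to some $\Gamma(\pi)$. Apply Lemma~\ref{lem:rigid} to $\eta\circ\varphi$ and to $\eta\circ\psi$. Either $x$ and $y$ are skeleton vertices congruent modulo $4\Z^2$, or they are the roots of the $i$th markers, for the same $i$, at two such vertices. Since $S(Q)$ fits in a square of side $3$, congruent vertices of $S(Q)$ are equal.
\end{proof}

An \emph{occurrence} of a block $Q$ in $G$ is the restriction to $S(Q)$ of a homomorphism $\Gamma(Q)\to G$. A \emph{cell} of $G$ is a pair formed by a label and an occurrence of the $1\times1$ block with that label. By restriction, an occurrence of $Q$ has a cell at each position of $Q$. The next lemma is the only place where we use the degree bound on $G$, apart from the appeal to Theorem~\ref{thm:universal}.

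\begin{lem}\label{lem:unique}
Let $G\in\Deg_\Delta$ be clean.
\begin{enumerate}[(a)]
\item Let $Q$ be a block with both sides at least $2$. Two occurrences of $Q$ that have the same cell at some position are equal.
\item In every non-empty set of cells with the same label, some cell uses a vertex of $G$ that no other cell of the set uses.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q$ be any block and let $\varphi,\psi:\Gamma(Q)\to G$ be homomorphisms. Suppose that they agree at a skeleton vertex $v$ that has degree $\Delta$ in $\Gamma(Q)$. The neighbours of $v$ are principal, so $\varphi$ is injective on them. By the degree bound, it maps them \emph{onto} the neighbourhood of $\varphi(v)$. Hence for each neighbour $y$ of $v$ there is a neighbour $x$ with $\varphi(x)=\psi(y)$, and $x=y$ by Lemma~\ref{lem:align}. So $\varphi$ and $\psi$ agree at all neighbours of $v$.

All vertices of $S(Q)$ have degree $\Delta$ in $\Gamma(Q)$, except the midpoints on the border of the block. Those of degree $\Delta$ induce a connected subgraph, and each border midpoint has a neighbour in it. Thus $\varphi$ and $\psi$ agree on $S(Q)$ as soon as they agree at one vertex $o+c$. This proves (a). It also shows that a cell with a given label is determined by its image of $o$. By Lemma~\ref{lem:align}, no cell with that label sends a different vertex of $K$ there, which proves (b).
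\end{proof}

\subsection{Rectangles}
In this subsection $G$ is a clean graph in $\Deg_\Delta$. The \emph{window} of a picture at a position $c$ is the block of all its positions at distance at most $1$ from $c$ in the maximum norm, with $c$ distinguished as the \emph{centre}. The shape of a window is determined by the flags of its centre.

\begin{lem}\label{lem:coherent}
Let $\varphi$ and $\psi$ be occurrences of windows $W$ and $W'$. Suppose that the cell of $\psi$ at the centre of $W'$ is the cell of $\varphi$ at a position $c\in W$, and translate $W'$ so that its centre is $c$. Then, up to a common translation, $W$ and $W'$ are windows of one picture, and $\varphi$ and $\psi$ have the same cell at every position of $W\cap W'$.
\end{lem}
\begin{proof}
Extend $\varphi$ and $\psi$ to $\Gamma(W)$ and $\Gamma(W')$, and take a homomorphism $\eta$ from the union of their images to some $\Gamma(\pi)$. By Lemma~\ref{lem:rigid}, $\eta\circ\varphi$ and $\eta\circ\psi$ are label-preserving translations. They agree on $K+c$, so they are translations by the same vector. This gives the first claim. As $\pi$ has both sides at least $2$ and the two centres are at distance at most $1$, the block $W\cap W'$ has both sides at least $2$. Now apply Lemma~\ref{lem:unique}(a).
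\end{proof}

A cell $a$ is \emph{surrounded} if it is at the centre of an occurrence of a window. By Lemma~\ref{lem:coherent}, this window and this occurrence are unique. For $d\in\{-1,0,1\}^2$, let $a[d]$ be the cell of that occurrence at offset $d$ from the centre, if there is one. When $a$ and $a[d]$ are both surrounded, the same lemma gives
\begin{equation}\label{eq:shift}
a[d][e]=a[d+e]\qquad\text{whenever } d,\,e,\,d+e\in\{-1,0,1\}^2,
\end{equation}
where one side is defined exactly when the other is.

The \emph{predecessors} of $a$ are $\lft(a)=a[(-1,0)]$, which exists unless $a$ has the left flag, and $\dwn(a)=a[(0,-1)]$, which exists unless $a$ has the bottom flag. The \emph{grown} cells form the least set that contains every surrounded cell all of whose predecessors are in the set. A \emph{corner} is a grown cell with the right and top flags.

\begin{lem}\label{lem:rect}
For every corner $a$ there are a picture $\pi_a$ and an injective, label-preserving map $f$ from its positions to grown cells, such that $f(w,h)=a$ and
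\[
f(i-1,j)=\lft(f(i,j))\ \ (i>1),\qquad f(i,j-1)=\dwn(f(i,j))\ \ (j>1).
\]
The images of these maps for distinct corners are disjoint.
\end{lem}
\begin{proof}
The predecessors of a grown cell are grown at an earlier stage, so $\lft$ and $\dwn$ can be iterated only finitely often. The map $\lft$ preserves the bottom and top flags. The map $\dwn$ preserves the left and right flags and the letter. By~\eqref{eq:shift} the two maps commute on grown cells.

Let $w-1$ and $h-1$ be the numbers of times that $\lft$ and $\dwn$, respectively, can be applied to $a$. No label has two opposite flags, so $w,h\geq2$. Set $f(i,j)=\lft^{w-i}(\dwn^{h-j}(a))$. Then $\lft$ can be applied to $f(i,j)$ exactly $i-1$ times, and $\dwn$ exactly $j-1$ times. So $f$ is injective, and the left and bottom flags are where they should be. So are the right and top flags, since a value of $\lft$ has no right flag and a value of $\dwn$ has no top flag. The residues modulo $4$ are correct at $f(1,1)$, hence everywhere. The letters are constant on columns, and they define the word of $\pi_a$.

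By~\eqref{eq:shift}, $\lft(a')[(1,0)]=a'$ and $\dwn(a')[(0,1)]=a'$ for every grown $a'$ that has these predecessors. So we recover $a$ from any cell $f(i,j)$ by moving right until we meet the right flag, and then up until we meet the top flag. The last claim follows.
\end{proof}

We call the image of $f$ the \emph{rectangle} of $a$.

\subsection{Construction of $H$}
The \emph{states} are the tiles together with two more symbols, \textsf{off} and \textsf{on}. We identify them with the elements of a cyclic group $\Z_N$. The colours are the functions from $\Lambda$ to $\Z_N$. Under a colouring $\gamma$ of a graph, the \emph{state of a cell} with label $\lambda$ is the sum of $\gamma(x)(\lambda)$ over the vertices $x$ used by the cell, taken with one term for each vertex of $K$. A sum is more than this section needs, but it will be essential for planar graphs.

\begin{lem}\label{lem:free}
If $G\in\Deg_\Delta$ is clean, then every assignment of states to its cells arises from a colouring.
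\end{lem}
\begin{proof}
Different labels use different coordinates of the colours, so fix a label $\lambda$. By repeated use of Lemma~\ref{lem:unique}(b), we can list the cells with label $\lambda$ so that each uses a vertex that no earlier one uses. Go through the list, and adjust the $\lambda$-coordinate of that vertex to give the cell its state. This is possible because occurrences are injective, and it does not affect earlier cells.
\end{proof}

We impose three rules on an occurrence of a window, whose central cell we call $a$.
\begin{enumerate}[(R1)]
\item If no predecessor of $a$ is \textsf{off}, then $a$ is not \textsf{off}.
\item If $a$ has the right and top flags, then its state is \textsf{off} or a tile.
\item If the state of $a$ is a tile, then this tile is in the list of the label of $a$. Moreover the states of the predecessors of $a$ are tiles, which match it horizontally and vertically, respectively.
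\end{enumerate}
Let $\mathfrak{F}$ be the finite set that consists of the following patterns:
\begin{enumerate}[$\bullet$]
\item every colouring of every connected graph with at most $b$ vertices that has no homomorphism to any $\Gamma(\pi)$; and,
\item for every window $W$, every colouring of $\Gamma(W)$ under which the identity occurrence of $W$ breaks a rule.
\end{enumerate}
The state of a cell depends only on the colours of its vertices. So a colouring of $G$ is valid exactly when $G$ is clean and every occurrence of a window obeys the rules.

\begin{prop}\label{prop:main}
A graph $G\in\Deg_\Delta$ has a valid colouring if, and only if, it is clean and $\pi_a$ has a tiling for every corner $a$.
\end{prop}
\begin{proof}
Suppose that $G$ has a valid colouring. Then $G$ is clean. By (R1) and induction, no grown cell is \textsf{off}. By (R2), the state of every corner $a$ is a tile. By (R3) and Lemma~\ref{lem:rect}, the states on the rectangle of $a$ form a tiling of $\pi_a$.

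Conversely, choose a tiling of each $\pi_a$ and copy it to the rectangle of $a$. There is no conflict, as the rectangles are disjoint. Make the other grown cells \textsf{on} and all remaining cells \textsf{off}. Rule (R1) holds by the definition of grown cells. Rule (R2) holds because a grown cell with the right and top flags lies in its own rectangle. Rule (R3) holds because rectangles are closed under predecessors. Lemma~\ref{lem:free} provides a colouring with these states.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $H$ be given by Theorem~\ref{thm:universal} for $\Deg_\Delta$ and $\mathfrak{F}$. The triangle is not clean, so it has no homomorphism to $H$. Hence $H$ has no loop.

For a picture $\pi$, the graph $\Gamma(\pi)$ is clean and lies in $\Deg_\Delta\cap\Pla$. By Lemma~\ref{lem:rigid}, its cells are exactly the translates $K+c$ for $c\in\pi$, each with its own label. All of them are surrounded and grown. There is one corner, and its picture is $\pi$. By Proposition~\ref{prop:main}, $\Gamma(\pi)\to H$ if, and only if, $\pi$ has a tiling. With Lemma~\ref{lem:tiles}(a), this is the many-one reduction from $L$.

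Now let $G$ be any graph. We reject it unless it lies in $\Deg_\Delta$ and is clean; the latter means that it contains none of finitely many fixed subgraphs. The graphs $\Gamma(Q)$ are fixed too, so we can list all cells and all occurrences of windows in polynomial time. From these we compute the grown cells, the corners and the pictures $\pi_a$. The total number of positions in these pictures is at most the number of cells. By Proposition~\ref{prop:main} and Lemma~\ref{lem:tiles}(b), this is a conjunctive reduction to $L$.
\end{proof}

\section{Planar Graphs}\label{sec:planar}

We now prove Theorem~\ref{thm:planar}. Degrees are unbounded here, so markers can no longer use up the edges at a vertex. Instead we choose $K$ so that the skeletons of blocks are $3$-connected. Two copies of such a skeleton in a planar graph can still share vertices, but only along one face, and this gives part (a) of Lemma~\ref{lem:unique}. There is also a new difficulty: one vertex may belong to unboundedly many cells with the same label, so it cannot store the state of each. This is why a state was defined as a sum. An innermost cell always has a vertex to itself, which gives part (b). The rest of the construction is unchanged.

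\subsection{Encoding pictures}
In this section $K$ is the cube, drawn as on the right of Figure~\ref{fig:cells}. Its vertices are $(\pm\frac12,\pm\frac12)$ and $(\pm\frac14,\pm\frac14)$, and $o=(\frac14,\frac14)$. The skeleton $S(Q)$ is again the union of the translates $K+c$. It is a plane graph whose bounded faces have length four, so it is bipartite. Every vertex of the skeleton now carries exactly one marker. Names, markers, $\Gamma(Q)$, clean graphs, occurrences and cells are defined as before. The graphs $\Gamma(Q)$ lie in $\Deg_9\cap\Pla$.

Lemma~\ref{lem:marker} holds with the same proof. In the proof of Lemma~\ref{lem:rigid}, call every vertex of the skeleton main, and let close mean adjacent. For close $v$ and $v'$, the vertices $v_*$ and $v'_*$ are distinct, so a walk between their markers has length at least $3$. The path between the two roots has length exactly $3$, so again $\theta(v)=v_*$ and $\theta(v')=v'_*$. Edges have length at most $1$ in the maximum norm, so $z_v$ is again constant. The last paragraph of the proof is unchanged. Thus Lemma~\ref{lem:rigid} holds, and with it Lemma~\ref{lem:align}.

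\begin{lem}\label{lem:three}
If $Q$ is a block with both sides at least $2$, then $S(Q)$ is $3$-connected.
\end{lem}
\begin{proof}
Delete at most two vertices. The cube is $3$-connected, so what remains of each $K+c$ is connected. The cubes at two adjacent positions share two vertices. They still meet unless exactly these two were deleted, which happens for at most one pair of adjacent positions. The grid graph on the positions of $Q$ has no bridge, so what remains of $S(Q)$ is connected.
\end{proof}

\subsection{Overlapping copies}

\begin{lem}\label{lem:double}
Let $P$ be a $3$-connected graph, let $G$ be planar, and let $\varphi,\psi:P\to G$ be injective homomorphisms such that $\varphi(x)=\psi(y)$ implies $x=y$. Suppose that the set $D=\{x:\varphi(x)\neq\psi(x)\}$ is not empty. Then $D$ induces a connected subgraph of $P$, and every vertex outside $D$ has a neighbour in $D$.
\end{lem}
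\begin{proof}
Let $D_0$ be the vertex set of a component of $P[D]$, and let $B$ be the set of its neighbours outside $D_0$. Then $\varphi$ and $\psi$ agree on $B$. It suffices to show that $D_0\cup B$ is all of $P$. If not, let $E$ be a component of $P-(D_0\cup B)$. Its neighbours lie in $B$ and separate it from $D_0$, so there are at least three of them. Choose three, and let $X$ be their common image under $\varphi$ and $\psi$.

By hypothesis, the sets $\varphi(D_0)$, $\psi(D_0)$, $\varphi(E)$ and $X$ are pairwise disjoint. Each of the first three is connected and has a neighbour of every vertex of $X$. This is a $K_{3,3}$ minor of $G$, a contradiction.
\end{proof}

\begin{lem}\label{lem:uniqueplanar}
Both parts of Lemma~\ref{lem:unique} hold for every clean planar graph $G$.
\end{lem}
\begin{proof}
For (a), suppose that two distinct occurrences of $Q$ have the same cell at $c$. By Lemmas~\ref{lem:align} and~\ref{lem:three}, we may apply Lemma~\ref{lem:double} to them with $P=S(Q)$. But they agree at $o+c$ and at all its neighbours in $S(Q)$, which contradicts that lemma.

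For (b), fix a drawing of $G$ in the plane. Each cell $\varphi$ of the given set draws a cube, whose faces are bounded by induced $4$-cycles. Let $R(\varphi)$ be the closed disc bounded by its outer cycle. Choose $\varphi$ with $R(\varphi)$ minimal under inclusion, and a vertex $x$ of $K$ whose image is not on this outer cycle.

Suppose that another cell $\psi$ of the set uses $\varphi(x)$. By Lemma~\ref{lem:align}, $\psi(x)=\varphi(x)$. Apply Lemma~\ref{lem:double} with $P=K$. The graph $\psi(K[D])$ is connected and disjoint from $\varphi(K)$, so it lies in one face $F$ of $\varphi(K)$. Every other vertex of $\psi(K)$ is a vertex of $\varphi(K)$ with a neighbour in $\psi(D)$, so it lies on the boundary of $F$. In particular $\varphi(x)$ does, so $F$ is a bounded face. An edge of $\psi(K)$ with no end in $\psi(D)$ is an edge of $\varphi(K)$ with both ends on the boundary of $F$, so it belongs to that boundary. Hence $\psi(K)$ is drawn in the closure of $F$. This closure is a disc strictly contained in $R(\varphi)$, and it contains $R(\psi)$. That contradicts the choice of $\varphi$.
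\end{proof}

\subsection{Universal structure}
\begin{proof}[Proof of Theorem~\ref{thm:planar}]
The proofs of Lemmas~\ref{lem:coherent}, \ref{lem:rect} and~\ref{lem:free} and of Proposition~\ref{prop:main} use the shape of $K$ and the class of inputs only through Lemmas~\ref{lem:rigid}, \ref{lem:align} and~\ref{lem:unique}. They therefore hold for clean planar graphs, with $\mathfrak{F}$ defined from the new graph $K$. Let $H$ be given by Theorem~\ref{thm:universal} for $\Pla$ and $\mathfrak{F}$. It has no loop, as the triangle is planar and not clean.

As in the proof of Theorem~\ref{thm:degree}, the graph $\Gamma(\pi)\in\Deg_9\cap\Pla$ maps to $H$ exactly when $\pi$ has a tiling. Conversely, we can test in polynomial time whether a graph $G$ is planar and clean and, if so, compute its pictures $\pi_a$. Then $G\to H$ exactly when they all have tilings. Lemma~\ref{lem:tiles} gives the two reductions.
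\end{proof}

\section{Complexity aspects}\label{sec:complexity}

\subsection{Intermediate problems}
Ladner~\cite{Lad} proved that if $\mathrm{P}\neq\mathrm{NP}$, then some language in NP is neither in P nor NP-hard under polynomial-time Turing reductions. We can now answer the question of the introduction.

\begin{cor}\label{cor:ladner}
Let $\mathcal{C}$ be $\Pla$, $\Deg_\Delta$ or $\Deg_\Delta\cap\Pla$, where $\Delta\geq3$. Every language in NP is equivalent to $H\Col(\mathcal{C})$ for some graph $H$. In particular, if $\mathrm{P}\neq\mathrm{NP}$, then there is a graph $H$ for which $H\Col(\mathcal{C})$ is neither in P nor NP-complete.
\end{cor}
\begin{proof}
Membership of these classes is decidable in polynomial time, so the first claim follows from Theorems~\ref{thm:degree} and~\ref{thm:planar}. For the second, apply the first to Ladner's language.
\end{proof}

For example, there is a graph $H$ such that $H$-colouring planar graphs of degree at most three is equivalent to graph isomorphism. The bound $\Delta\geq3$ is best possible, because $H\Col(\Deg_2)$ is always in P. The dependence of $H$ on $\Delta$ is necessary as well: by~\cite{HN90,Sig}, for each $H$ and all large enough $\Delta$, the problem $H\Col(\Deg_\Delta)$ is in P or NP-complete.

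\subsection{Two occurrences per variable}
Let $\mathcal{R}$ be a finite set of relations on a finite domain. The \emph{edge constraint satisfaction problem} of $\mathcal{R}$ asks whether a conjunction of constraints from $\mathcal{R}$, in which every variable occurs at most twice, is satisfiable. Its complexity has been studied mainly over the Boolean domain~\cite{Fed,KKR}. Over arbitrary finite domains there is no dichotomy, unless $\mathrm{P}=\mathrm{NP}$.

\begin{cor}
Every language in NP is equivalent to the edge constraint satisfaction problem of some set of eight ternary relations on a finite domain.
\end{cor}
\begin{proof}
Take $H$ from Theorem~\ref{thm:degree} with $\Delta=3$. The domain consists of the ordered pairs of adjacent vertices of $H$, and two more values $\bot_+$ and $\bot_-$. For $\varepsilon\in\{+,-\}^3$, let $R_\varepsilon$ contain the triples $(d_1,d_2,d_3)$ for which some vertex $v$ of $H$ has the following property: each $d_i$ is either $\bot_{\varepsilon_i}$, or a pair whose first entry (if $\varepsilon_i=+$) or second entry (if $\varepsilon_i=-$) is $v$.

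In an instance, each occurrence of a variable has a sign. A variable whose occurrences all have the same sign can take the value $\bot$ of that sign. A variable with two opposite signs must take a pair of adjacent vertices, which are then the vertices $v$ chosen by its two constraints. Form a multigraph on the constraints, with one edge for each variable of the latter kind. It has degree at most three, and the instance is satisfiable exactly when it maps to $H$. We may reject if it has a loop, and ignore parallel edges. Conversely, every graph in $\Deg_3$ arises in this way: orient it arbitrarily and fill the unused places with new variables.
\end{proof}

\subsection{Recognising the tractable cases}
For unrestricted inputs, the tractable templates are the bipartite graphs~\cite{HN90}. Under our restrictions no algorithm can recognise them.

\begin{cor}
Assume that $\mathrm{P}\neq\mathrm{NP}$, and let $\mathcal{C}$ be as in Corollary~\ref{cor:ladner}. Given $H$, it is undecidable whether $H\Col(\mathcal{C})$ is in P, and undecidable whether it is NP-complete.
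\end{cor}
\begin{proof}
We first check that $H$ can be computed from a clocked machine for $L$. The tiling system clearly can. So can $\mathfrak{F}$. Indeed, if a connected graph with at most $b$ vertices maps to some $\Gamma(\pi)$, we can delete unused rows and columns four at a time until the size of $\pi$ is bounded by a computable function of $b$.

The universal structure of~\cite{Mad} is obtained by truncated products from the valid coloured structures of bounded tree-depth, up to an explicit size. The only other datum is the number of parts needed so that any $m$ parts induce a graph of tree-depth at most $m$, where $m$ is determined by $\mathfrak{F}$. For $\Deg_\Delta$ we may use a proper colouring of the $m$th power of the graph, with $\Delta^m+1$ colours. For $\Pla$, a fixed polynomial in $m$ suffices~\cite{PS}.

Given a Turing machine $M$, let $L_M$ be the set of satisfiable formulae $x$ such that $M$ halts on the empty input within $|x|$ steps. If $M$ never halts, then $L_M$ is empty and the corresponding colouring problem is in P. If $M$ halts, then $L_M$ is NP-complete, and so is the colouring problem. A procedure for either question would thus decide the halting problem.
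\end{proof}

\section{Conclusion}

\subsection*{Our results}
Up to polynomial-time equivalence, every language in NP is an $H$-colouring problem on planar graphs, and an $H$-colouring problem on graphs of degree at most $\Delta$, for each $\Delta\geq3$. So, unless $\mathrm{P}=\mathrm{NP}$, the dichotomy of Hell and \Nesetril{} survives neither restriction, and that of Bulatov and Zhuk does not survive a limit of two occurrences per variable. Universal structures were known to explain the unexpected tractable cases on these classes. They also produce cases of every other complexity in NP.

\subsection*{Some technical questions}
Our templates are enormous, and we have not tried to make them small. In particular, our results say nothing about the Boolean edge constraint satisfaction problem. They also leave room for a dichotomy within special families of templates. \emph{Is there a dichotomy on planar inputs when $H$ is itself planar, or has no cycle of length four?}

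\subsection*{Future work}
A minor-closed class either has bounded tree-width, in which case every $H$-colouring problem on it is in P, or contains all planar graphs. Theorem~\ref{thm:universal} holds for every proper minor-closed class, but Lemma~\ref{lem:double} relies on the exclusion of $K_{3,3}$. \emph{Does dichotomy fail on every proper minor-closed class of unbounded tree-width?}

Counting is another natural direction. The passage from patterns to a universal structure does not preserve the number of solutions, so our proof does not apply there. \emph{Can counting $H$-colourings of planar graphs, or of graphs of bounded degree, have intermediate complexity?}

\subsection*{Related work}
The failures of dichotomy that we know of in this area enlarge the class of problems. Feder and Vardi~\cite{FV} drop one of the syntactic restrictions of MMSNP, Kun and \Nesetril{}~\cite{KN} forbid injective or full homomorphic images, and Bodirsky and Grohe~\cite{BG} allow infinite templates; see~\cite{BBHS} for recent work in the last direction. Here the template is a finite undirected graph and only the inputs are restricted. The kind of restriction matters. Guzm\'an-Pro and Martin~\cite{GM} proved that a dichotomy does hold when the inputs are required to be homomorphic to a second fixed finite structure.

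\end{document}
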